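\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\title{\bf How much expansion does a self-covering really need?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\long\def\symbolfootnote[#1]#2{\begingroup%
\def\thefootnote{\fnsymbol{footnote}}\footnote[#1]{#2}\endgroup}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\End}{{\rm End}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\im}{{\rm im}\,}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\lies}{{\mathfrak s}}
\newcommand{\liek}{{\mathfrak k}}
\newcommand{\qed}{\hfill {$\Box$}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
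\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Open Question}
\begin{document}
\maketitle

\begin{abstract}
Expanding maps of closed manifolds are topologically conjugate to affine endomorphisms of
infra-nilmanifolds. We show that expansion is not needed to produce the affine model.
A self-covering of a closed manifold has an expanding affine endomorphism as a factor, with the
same fundamental group, if and only if it is non-contracting on average and has no periodic
essential loop. The main tool is that, for every self-covering $f$, the fundamental group has a
rational representation whose kernel lies in $\bigcap_k f^k_\sharp(\Pi_1)$. When this intersection
is finite, it follows with no metric hypothesis that the fundamental group is virtually nilpotent
or contains a non-abelian free group.\\
Finally, we show that the corresponding statement for abstract groups is false. We construct a
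$3$-generated solvable group of exponential growth with an injective endomorphism of index $2$
whose iterated images intersect trivially. This answers a question of Nekrashevych and Pete.%
\symbolfootnote[0]{{\bf Keywords:} Expanding map, Self-covering, Infra-nilmanifold, Affine map, Strongly scale-invariant group}
\symbolfootnote[0]{{\bf MSC 2020:} 37D20, 20F65, 20E18, 57M10}
\end{abstract}

\section{Introduction}

The classification of expanding maps is due to M.~Shub, J.~Franks and M.~Gromov
(\cite{shub,franks,gromov}). Its precise form was established by K.~Dekimpe
(\cite[Theorem 4.4]{dek}): if $f$ is an expanding map of a closed manifold $M$, then $\Pi_1(M)$ is the
fundamental group of an infra-nilmanifold, and every such infra-nilmanifold carries an expanding
affine endomorphism which is topologically conjugate to $f$. The proof starts from Franks' observation
that expansion forces $\Pi_1(M)$ to have polynomial growth, after which Gromov's theorem applies.
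There are versions for positively expansive maps (\cite{hiraide}) and for expanding (virtual)
endomorphisms of groups (\cite{gelbrich}, \cite[Section 6.1]{nekbook}). These also rest on strict and
uniform expansion.

V.~Nekrashevych and G.~Pete (\cite[Question 1.1]{np}) asked whether expansion can be forgotten
altogether. Call a finitely generated group $\Gamma$ \emph{strongly scale-invariant} if it has an injective
endomorphism $\varphi$, with image of finite index, such that $\bigcap_k\varphi^k(\Gamma)$ is finite. Must
such a group have polynomial growth? A positive answer is stated as a conjecture in \cite{vl,dere}. It was
proved by W.~van Limbeek when all $\varphi^k(\Gamma)$ are normal (\cite{vl}), by S.~Hurder, O.~Lukina and
van Limbeek when a profinite version of the intersection is finite too (\cite{hlv}), by J.~Der\'e for
virtually polycyclic groups (\cite{dere}), and by Der\'e and M.~Pengitore for virtually solvable groups of
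finite abelian ranks (\cite[Theorem 7.9]{dp}).

\medskip

The aim of this paper is to find out how much expansion is needed. Our main result
(Theorem~\ref{main}) replaces expansion by two conditions which are necessary as well as sufficient.
\begin{quote}
A self-covering $f$ of a closed manifold is semiconjugate to an expanding affine endomorphism of an
infra-nilmanifold, by a map inducing an isomorphism of fundamental groups, if and only if $f$ is
non-contracting on average and has no periodic essential loop.
\end{quote}
The first condition (Definition~\ref{defs}) holds as soon as $\|Df(v)\|\geq\|v\|$ for all tangent vectors
$v$, and it even allows $f$ to contract on part of $M$. For an expanding map the semiconjugacy is a
homeomorphism, so that the theorem of \cite{dek} is a special case. Franks' growth estimate is not
available under these hypotheses, and we do not use Gromov's theorem.

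Instead we prove that the fundamental group is linear. As in \cite{vl,hlv}, we start from C.~Reid's
decomposition of the profinite completion (\cite{reid}) and from the structure theory of contraction groups
of H.~Gl\"ockner and G.~Willis (\cite{gw}). The new point is that, for a self-covering of a closed manifold, the
contraction group is torsion free. This gives a rational representation with kernel in
$\bigcap_k f_\sharp^k(\Pi_1(M))$ (Theorem~\ref{linear}). It also gives a result without any metric hypothesis
(Theorem~\ref{nofree}): if this intersection is finite and $\Pi_1(M)$ contains no non-abelian free group,
then $\Pi_1(M)$ is virtually nilpotent.

\medskip

It turns out that the manifold cannot be left out of this last statement. In the final section we construct a
solvable, strongly scale-invariant group of exponential growth (Theorem~\ref{counter}), so the conjecture
above is false. That section can be read independently of the others. One case remains undecided: we have not been
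able to exclude free subgroups in Theorem~\ref{nofree}.

\section{Self-coverings and endomorphisms of their fundamental groups}

Throughout, $M$ is a closed connected smooth manifold with a Riemannian metric, and $f:M\to M$ is a continuous
covering map of degree $d\geq1$. We view $\Gamma=\Pi_1(M)$ as the group of covering transformations of the
universal cover $\tilde M$. A lift $\tilde f$ of $f$ is a homeomorphism of $\tilde M$, and
\[ \varphi:\Gamma\to\Gamma:\;\gamma\mapsto\tilde f\gamma\tilde f^{-1} \]
is an injective endomorphism whose image has index $d$. Choosing another lift changes $\varphi$ by an inner
automorphism. We put
\[ \Gamma_\varphi=\bigcap_{k\geq0}\varphi^k(\Gamma). \]
For a path $c$ in $M$, let $|c|$ be the distance between the endpoints of a lift of $c$ to $\tilde M$. So $|c|$ is
at most the length of $c$.

\begin{definition}\label{defs}
The covering $f$ is \emph{non-contracting on average} if there is a point $m_0\in M$ such that for every loop $c$ at $m_0$
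\[ \sup_{k\geq1}\ \frac1{d^k}\sum_{f^k\circ c'=c}|c'|<\infty, \]
where the sum runs over the $d^k$ lifts $c'$ of $c$ under $f^k$.\\
A \emph{periodic essential loop} is a closed curve $c$ which is not null-homotopic and which is freely homotopic to
$f^k\circ c$ for some $k\geq1$.
\end{definition}

The first notion does not depend on the metric. The absence of periodic essential loops means that $\varphi^k(\gamma)$ is
not conjugate to $\gamma$ when $\gamma\neq1$ and $k\geq1$.

\begin{remark}\label{examples}
Suppose that $f$ is a local diffeomorphism with
\[ \frac1d\sum_{y\in f^{-1}(x)}\|(D_yf)^{-1}\|\leq1\quad\mbox{for all }x\in M. \]
Then taking the preimage of a curve multiplies its total length by at most $d$, so $f$ is non-contracting on average.

An expanding map is clearly non-contracting on average. It has no periodic essential loop either. Indeed, if
$f^k\circ c$ is homotopic to $c$, then repeated lifting of homotopies yields closed curves $c_j$, homotopic to $c$, with
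$f^{kj}\circ c_j=c$. For a smooth $c$ the lengths of the $c_j$ tend to $0$.

Neither condition implies the other, as the identity map and a hyperbolic automorphism of a torus show.
\end{remark}

We follow \cite{dek} for infra-nilmanifolds. Thus $N$ is a connected, simply connected nilpotent Lie group,
$F\subseteq\Aut(N)$ is finite, and $\Gamma$ is a torsion free uniform discrete subgroup of $N\rtimes F$ which projects onto $F$.
An element $\alpha\in\Aff(N)=N\rtimes\Aut(N)$ with $\alpha\Gamma\alpha^{-1}\subseteq\Gamma$ induces an \emph{affine endomorphism}
$\bar\alpha$ of the infra-nilmanifold $\Gamma\backslash N$. The eigenvalues of $\alpha$ are those of the differential of its
linear part, and $\bar\alpha$ is expanding when all of them have modulus $>1$. We allow $N$ to be a point. Three facts will be used.
\begin{itemize}
\item[(I1)] Every finitely generated, torsion free, virtually nilpotent group is the fundamental group of an
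infra-nilmanifold (\cite[Theorem 3.1.3]{dekbook}).
\item[(I2)] Every injective endomorphism of such a group $\Gamma\subseteq N\rtimes F$ is conjugation by some $\alpha\in\Aff(N)$
(\cite{lr}, see \cite[Theorem 2.2]{dek}).
\item[(I3)] If $1$ is an eigenvalue of this $\alpha$, then the endomorphism fixes a non-trivial element of $\Gamma$
(\cite[Lemmas 4.2 and 4.3]{dek}).
\end{itemize}

\section{A rational representation of the fundamental group}

Let $G$ be the profinite completion of $\Gamma$. Since $\varphi$ is an isomorphism onto a subgroup of finite index, it induces
an open embedding $G\to G$, again denoted by $\varphi$. The preimage of $\varphi^k(G)$ in $\Gamma$ is $\varphi^k(\Gamma)$.

We first recall the decomposition of \cite{reid}. Let $G_m$ be the intersection of the kernels of all continuous morphisms
from $G$ to groups of order at most $m$. As $\Gamma$ is finitely generated, the $G_m$ form a basis of open normal subgroups,
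and $\varphi(G_m)\subseteq G_m$. On each finite group $G/G_m$, the sequence $\varphi^{k!}$ is eventually constant and idempotent. Hence
\[ e=\lim_{k\to\infty}\varphi^{k!} \]
is a continuous idempotent endomorphism of $G$ which commutes with $\varphi$. We obtain
\[ G=C\rtimes D,\qquad C=\ker e,\quad D=e(G). \]
Both factors are mapped into themselves by $\varphi$, and $\varphi^k(c)\to1$ for all $c\in C$. Since $\varphi$ is injective,
$\varphi(G)\cap C=\varphi(C)$, so $\varphi(C)$ is open in $C$. Finally, $D\subseteq\varphi^k(G)$ for all $k$, so
\begin{equation}\label{preD}
\mbox{the preimage of $D$ in $\Gamma$ is contained in $\Gamma_\varphi$.}
\end{equation}

So far we have only used that $\Gamma$ is finitely generated. The manifold enters in the next proposition. The last
step of its proof is a familiar argument with the transfer in top degree (compare \cite[I.3.3]{serre}).

\begin{proposition}\label{torsionfree}
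The group $C$ is torsion free.
\end{proposition}

\noindent\underline{Proof:}
Fix a prime $p$. Let $W$ be the space of locally constant functions $G\to\F_p$, on which $\Gamma$ acts by left translations.
For a closed subgroup $H$ of $G$, let $W_H$ be the submodule of right $H$-invariant functions. We use cohomology of $M$
with these local coefficients. If $U$ is an open subgroup with preimage $\Gamma_U$ in $\Gamma$, then
$H^*(M;W_U)=H^*(\Gamma_U\backslash\tilde M;\F_p)$. As $M$ is a finite complex, $H^*(M;W)$ is the direct limit of the cohomology
groups of all finite covers of $M$.

We claim that
\begin{equation}\label{onto}
H^*(M;W_C)\longrightarrow H^*(M;W)\quad\mbox{is surjective.}
\end{equation}
A given class $\xi\in H^*(M;W)$ comes from $H^*(M;W_U)$ for some $U=G_m$. Put $U'=e^{-1}(U)$ and $\Delta=\Gamma_{U'}$.
Then $C\subseteq U'$, $\varphi(\Delta)\subseteq\Delta$, and $\varphi^k(\Delta)\subseteq\Gamma_U$ for some $k$. Write
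$M_j=\varphi^j(\Delta)\backslash\tilde M$, and let $q_{j,i}:M_j\to M_i$ be the projection for $j\geq i$. The map $\tilde f$ induces a
self-covering $f_0$ of $M_0$, and $\tilde f^j$ induces a homeomorphism $u_j:M_0\to M_j$. These maps satisfy
\[ q_{j,i}\circ u_j=u_i\circ f_0^{\,j-i}. \]
The class $\xi$ is represented by some $\eta\in H^*(M_k;\F_p)$. Now $\Phi=f_0^*$ is an endomorphism of the finite-dimensional
space $H^*(M_0;\F_p)$, so $\im\Phi^i=\im\Phi^{i+k}$ for large $i$. Choose such an $i$ and a class $\zeta$ with
$\Phi^iu_k^*\eta=\Phi^{i+k}\zeta$. With $j=i+k$ this equation reads
\[ u_j^*q_{j,k}^*\eta=u_j^*q_{j,0}^*\zeta. \]
Therefore $\eta$ and $\zeta$ agree on the finite cover $M_j$, and $\xi$ is represented by $\zeta\in H^*(M;W_{U'})$. Since
$W_{U'}\subseteq W_C$, this proves (\ref{onto}).

Suppose now that $a\in C$ has order $p$, and let $E=\langle a\rangle$. Define the $\Gamma$-equivariant operator $\tau$ on $W$ by
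$(\tau w)(g)=w(ga)-w(g)$. The space $W$ is the union of the $W_U$ with $U$ open and normal and $a\notin U$, and each of these is a free
module over $\F_p[E]=\F_p[\tau]/(\tau^p)$. Hence $\tau^i$ induces an isomorphism from $\ker\tau^{i+1}/\ker\tau^i$ onto
$\ker\tau=W_E$, for $0\leq i\leq p-1$. In particular we have an exact sequence
\[ 0\longrightarrow\ker\tau^{p-1}\longrightarrow W\stackrel{\tau^{p-1}}{\longrightarrow}W_E\longrightarrow0, \]
whose first term has a finite filtration with quotients isomorphic to $W_E$.

Since $H^0(M;W_E)\neq0$ and $M$ is finite-dimensional, there is a largest $j$ with $H^j(M;W_E)\neq0$. Then
$H^{j+1}(M;\ker\tau^{p-1})=0$, so $\tau^{p-1}$ maps $H^j(M;W)$ onto $H^j(M;W_E)$. But $\tau^{p-1}$ vanishes on $W_C$, so this
map is zero by (\ref{onto}). This is a contradiction. \qed

We need the following consequence of \cite[Theorem B]{gw} and \cite[Theorem 3.5]{wang}.

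\begin{theorem}\label{GW}
Let $H$ be a torsion free, totally disconnected, locally compact group with an automorphism whose powers converge pointwise to $1$.
Then $H\cong\prod_p{\bf N}_p(\Q_p)$, where $p$ runs over finitely many primes and ${\bf N}_p$ is a unipotent algebraic group over $\Q_p$.
\end{theorem}

\begin{theorem}\label{linear}
For every self-covering $f$ of $M$ there exist a representation $\rho:\Gamma\to\GL_n(\Q)$ and a matrix $\theta\in\GL_n(\Q)$ such that
\[ \ker\rho\subseteq\Gamma_\varphi\qquad\mbox{and}\qquad\rho(\varphi(\gamma))=\theta\rho(\gamma)\theta^{-1}\quad\mbox{for all }\gamma\in\Gamma. \]
\end{theorem}

\noindent\underline{Proof:}
The direct limit of $C\stackrel{\varphi}{\to}C\stackrel{\varphi}{\to}\cdots$ is a locally compact group in which $C$ is compact and open.
By Proposition~\ref{torsionfree}, Theorem~\ref{GW} applies to it. Compact subgroups of ${\bf N}_p(\Q_p)$ are pro-$p$ groups, so
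$C=\prod_pC_p$, where the Sylow subgroup $C_p$ is compact and open in ${\bf N}_p(\Q_p)$. Fix one of these finitely many primes.

An open embedding $C_p\to C_p$ is analytic, and its differential is the differential of a unique algebraic automorphism of ${\bf N}_p$.
The two maps agree near $1$, and hence on $C_p$, because roots are unique in ${\bf N}_p(\Q_p)$. We apply this to $\varphi$ and to the
conjugations by elements of $D$. The result is a continuous morphism from $G=C\rtimes D$ to the $\Q_p$-points of the linear algebraic group
${\bf N}_p\rtimes\Aut({\bf N}_p)$, in which $\varphi$ is realized by a conjugation. After choosing a faithful representation of this group and a
$G$-invariant lattice, we have a continuous $\rho_p:G\to\GL_l(\Z_p)$, injective on $C_p$, and a matrix $\theta_p\in\GL_l(\Q_p)$ with
\begin{equation}\label{equiv}
\rho_p(\varphi(g))=\theta_p\rho_p(g)\theta_p^{-1}\quad\mbox{for all }g\in G.
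\end{equation}

Next we make the entries algebraic. The center $Z$ of $C_p$ is a free $\Z_p$-module of finite rank. The set $Z\setminus Z^p$ is compact and
does not meet $\ker\rho_p$. So there is a $j\geq1$ such that $\rho_p(z)\not\equiv1\bmod p^j$ for all $z\in Z\setminus Z^p$. Let $A\subseteq\Q_p$ be
the finitely generated $\Q$-algebra generated by the entries of $\theta_p^{\pm1}$ and of the matrices in $\rho_p(\Gamma)$. Write its field of
fractions as $\Q(t_1,\ldots,t_r)(u)$, with the $t_i$ algebraically independent and $u$ algebraic over $\Q(t_1,\ldots,t_r)$. Move the $t_i$ to nearby
rational numbers. By the implicit function theorem, $u$ moves to a nearby root in $\Q_p$ of the specialized minimal polynomial. This gives
morphisms from $A$ to number fields contained in $\Q_p$, which are as close as we like to the inclusion on any given finite set. Applying one of them to the
entries, we get $\rho_p':\Gamma\to\GL_l(\Z_p)$ and $\theta_p'$, both defined over a number field, with $\rho_p'\equiv\rho_p\bmod p^j$ on the generators of $\Gamma$.
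The representation $\rho_p'$ extends continuously to $G$. The congruence, and the relation (\ref{equiv}) for $\rho_p'$ and $\theta_p'$, then hold on all of $G$.

For $c\in C$, the matrices $\rho_p'(\varphi^k(c))$ are conjugate to $\rho_p'(c)$ and tend to $1$. So $\rho_p'(c)$ is unipotent. For $z\in Z\setminus Z^p$ it follows
that $\rho_p'(z)$ is a non-trivial unipotent matrix, and so it has infinite order. Every non-trivial element of $Z$ is a positive power of such a $z$.
Thus $\rho_p'$ is injective on $Z$, and therefore on the nilpotent group $C_p$.

The closed subgroup $H=\bigcap_p\ker\rho_p'$ of $G$ is mapped into itself by $\varphi$, and hence by $e$. Moreover $H\cap C=1$, since all its Sylow subgroups
are trivial. For $g\in H$ we have $g\,e(g)^{-1}\in H\cap C$, so $H\subseteq D$. Now restrict scalars to $\Q$, and let $\rho$ and $\theta$ be the direct sums of the
$\rho_p'|_\Gamma$ and of the $\theta_p'$. (If $C=1$, take the trivial representation.) By (\ref{preD}) we have $\ker\rho\subseteq\Gamma_\varphi$. \qed

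\section{Linear groups which are conjugated into themselves}

In this section $\Gamma$ is a finitely generated subgroup of $\GL_n(\Q)$, and $\theta\in\GL_n(\Q)$ satisfies $\theta\Gamma\theta^{-1}\subseteq\Gamma$.
Let ${\bf G}$ be the Zariski closure of $\Gamma$. It is normalized by $\theta$, because its subgroup $\theta{\bf G}\theta^{-1}$ has the same dimension and the same
number of components. Let $\lies$ be the quotient of the rational Lie algebra of ${\bf G}$ by its solvable radical. The adjoint action gives a morphism
\[ \pi:\langle\Gamma,\theta\rangle\to\Aut(\lies). \]
The Zariski closure of $\pi(\Gamma)$ contains the identity component ${\bf S}$ of the algebraic group $\Aut(\lies)$.

The first lemma adapts Der\'e's argument for polycyclic groups (\cite{dere}), from which the use of the rigidity of tori and of twisted conjugacy is taken.

\begin{lemma}\label{unipotent}
Assume that $\pi(\theta)=1$ and that, for every $k\geq1$, only finitely many elements of $\Gamma$ commute with $\theta^k$. Then $\Gamma$ is virtually nilpotent.
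\end{lemma}

\noindent\underline{Proof:}
After passing to $\Gamma\cap{\bf G}^0$, we may assume that ${\bf G}$ is connected. After passing to a power, we may assume that $\theta$ lies in a connected algebraic group
normalizing ${\bf G}$. Let ${\bf U}$ be the unipotent radical of ${\bf G}$. Then $\theta$ acts trivially on the central torus of ${\bf G}/{\bf U}$, by the rigidity of tori.
It also acts trivially on the derived group of ${\bf G}/{\bf U}$, whose Lie algebra is $\lies$. So it acts trivially on ${\bf G}/{\bf U}$. Writing
$\varphi(\gamma)=\theta\gamma\theta^{-1}$ and $K=\Gamma\cap{\bf U}$, we find that $\gamma\varphi(\gamma)^{-1}\in K$ for all $\gamma\in\Gamma$. Consequently, $\Gamma$ acts on the set $K$ by
\[ \gamma*x=\gamma x\varphi(\gamma)^{-1}. \]

We claim that the subgroup $K$ has finitely many orbits for this action. The rational span $\liek$ of $\log K$ is a nilpotent Lie algebra, and every element of $\exp\liek$ has a
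positive power in $K$ (\cite[Chapter 6]{segal}). Since $\varphi$ has only finitely many fixed points, $\theta$ does not have the eigenvalue $1$ on $\liek$. Intersecting $K$ with the lower
central series of $\exp\liek$, we obtain a $\varphi$-invariant central series of $K$. Each factor $B$ is a torsion free abelian group of finite rank on which $\eta=1-\varphi$ is injective.
So $\eta$ satisfies an integer polynomial with constant term $m\neq0$. Then $mB\subseteq\eta(B)$, and $B/\eta(B)$ is finite. Finally, when $B$ is central, the number of orbits for $K$ is at most
$|B/\eta(B)|$ times the number of orbits for $K/B$. The claim follows by induction.

The stabilizer of $1$ in $\Gamma$ is the finite group ${\rm Fix}(\varphi)$. By the claim, the set of double cosets $K\backslash\Gamma/{\rm Fix}(\varphi)$ is finite. Hence the nilpotent group $K$
has finite index in $\Gamma$. \qed

The second lemma will allow us to reach the situation $\pi(\theta)=1$. It rests on Furstenberg's lemma (\cite[Lemma 3.2.1 and Corollary 3.2.2]{zimmer}): if $W$ is a finite-dimensional vector space over a
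local field of characteristic $0$, and a non-zero finite measure on $\PP(W)$ gives mass $0$ to every proper subspace, then the stabilizer of this measure in ${\rm PGL}(W)$ is compact. Working at infinity,
where bounded perturbations on the right become invisible, is also the idea behind proper proximality (\cite{bip}).

\begin{lemma}\label{inner}
Put $\Lambda=\pi(\Gamma)$ and $g=\pi(\theta)$, and let $\Sigma$ be a finite generating set of $\Lambda$. Suppose that for each $k\geq1$ we are given a finite non-empty set $Y_k$, a map $H:Y_k\to\Lambda g^k$
and, for every $s\in\Sigma$, a permutation $y\mapsto sy$ of $Y_k$ and elements $b(s,y)\in\Lambda$ such that
\[ H(sy)=s\,H(y)\,b(s,y)\quad\mbox{for all }y\in Y_k. \]
If the average over $Y_k$ of the word length of $b(s,y)$ is bounded independently of $k$ and $s$, then $g^k\in\Lambda$ for some $k\geq1$.
\end{lemma}

\noindent\underline{Proof:}
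Suppose not. Then $\lies\neq0$ and the sets $\Lambda g^k$, $k\geq1$, are pairwise disjoint. The group $\tilde\Lambda=\langle\Lambda,g\rangle$ consists of matrices over some ring $\Z[1/m]$. Let $V$ be the set consisting of the
real place and the primes dividing $m$. A subset of $\tilde\Lambda$ which is bounded at all places of $V$ is finite, so
\[ \min_{y\in Y_k}\ \max_{v\in V}\|H(y)\|_v\longrightarrow\infty. \]
Along a subsequence there are therefore a fixed $v\in V$ and numbers $R_k\to\infty$ such that $\|H(y)\|_v\geq R_k$ for a proportion at least $1/|V|$ of all $y\in Y_k$. Write $\lies_v=\lies\otimes\Q_v$.

\medskip

We first construct an invariant measure. Let $P=\PP(\End\,\lies_v)$. Let $Z\subseteq P$ be the closed set of limits of sequences $[h_i]$ with $h_i\in\tilde\Lambda$ and $\|h_i\|_v\to\infty$. It is invariant under left and right
multiplication by $\Lambda$. Choose $y$ uniformly in $Y_k$. By the bound on the average word length, the laws of the pairs $([H(y)],b(s,y))\in P\times\Lambda$ form a tight family. Passing to a further subsequence, we may assume that they
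converge to a probability measure $\kappa_s$, for each $s\in\Sigma$. The first marginal $\mu$ of $\kappa_s$ is independent of $s$, and $\mu(Z)\geq1/|V|$. Since $y\mapsto sy$ is a permutation, the image of $\kappa_s$ under the continuous map
$([A],b)\mapsto[sAb]$ is again $\mu$.

Choose $r\geq1$ such that $Z_r=\{[A]\in Z\mid{\rm rank}\,A=r\}$ has positive measure, and put $W=\bigwedge^r\lies_v$. Let $\nu$ be the image of $\mu|_{Z_r}$ under the map
\[ Z_r\to\PP(W):\;[A]\mapsto\im\textstyle\bigwedge^rA. \]
The linear maps $sAb$ and $sA$ have the same image, so $\nu$ is $\Lambda$-invariant.

Let $W_0\subseteq W$ be a subspace of minimal dimension with $\nu(\PP(W_0))>0$. Distinct translates of $\PP(W_0)$ have the same mass and intersect in null sets, so there are only finitely many of them. Hence $W_0$ is invariant under
${\bf S}$. By Furstenberg's lemma, $\Lambda^0=\Lambda\cap{\bf S}$ has bounded image in ${\rm PGL}(W_0)$. As ${\bf S}$ acts with determinant $1$, the image of $\Lambda^0$ in $\GL(W_0)$ is bounded too.

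\medskip

Next we show that a subgroup of finite index in $\tilde\Lambda$ is bounded on $W_0$. Choose $j\geq1$ with $g_0=g^j\in{\bf S}$, and put
\[ \Lambda_1=\bigcup_{k\geq0}g_0^{-k}\Lambda^0g_0^k={\bf S}\cap\bigcup_{k\geq0}g^{-k}\Lambda g^k. \]
Then $\Lambda_2=\Lambda_1\langle g_0\rangle$ is a subgroup of finite index in $\tilde\Lambda$, contained in ${\bf S}$. Let ${\cal B}\subseteq\End\,W_0$ be the linear span of the image of ${\bf S}(\Q_v)$. This algebra is semisimple, so its
trace form is non-degenerate. By Zariski density it has a basis consisting of images of elements $\lambda_1,\ldots,\lambda_q\in\Lambda^0$. For $h\in\Lambda_1$, each $h\lambda_i$ is conjugate in ${\bf S}(\Q_v)$ to an element of $\Lambda^0$, so its trace on $W_0$ is
bounded independently of $h$. It follows that $\Lambda_1$ is bounded on $W_0$. Since $g_0$ normalizes $\Lambda_1$, the group $\langle g_0\rangle$ is bounded in its action on ${\cal B}$ by conjugation. The image of ${\bf S}$ in $\GL(W_0)$ acts on ${\cal B}$ with
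finite kernel, and a morphism of algebraic groups with finite kernel is proper on $\Q_v$-points. So $\langle g_0\rangle$ is bounded on $W_0$, and hence so is $\Lambda_2$.

\medskip

Let ${\rm pr}:W\to W_0$ be an ${\bf S}$-equivariant projection. As $\tilde\Lambda$ is a finite union of cosets $\Lambda_2h$, the maps ${\rm pr}\circ\bigwedge^rh$ with $h\in\tilde\Lambda$ form a bounded set. If $[A]\in Z_r$, then $A=\lim t_ih_i$ with
$h_i\in\tilde\Lambda$ and scalars $t_i\to0$. Therefore ${\rm pr}\circ\bigwedge^rA=0$, and the line $\im\bigwedge^rA$ is not contained in $W_0$. This contradicts $\nu(\PP(W_0))>0$. \qed

\section{Self-coverings modelled on an affine endomorphism}

We return to a self-covering $f$ of $M$ and prove our main result.

\begin{theorem}\label{main}
For a self-covering $f$ of a closed connected manifold $M$, the following are equivalent:
\begin{enumerate}
\item $f$ is non-contracting on average and has no periodic essential loop.
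\item There exist an expanding affine endomorphism $\bar\alpha$ of an infra-nilmanifold $\Gamma\backslash N$ and a continuous map $h:M\to\Gamma\backslash N$, inducing an isomorphism of fundamental groups, such that
$h\circ f=\bar\alpha\circ h$.
\end{enumerate}
If these conditions hold, then $\Gamma\backslash N$ may be taken to be any infra-nilmanifold with fundamental group isomorphic to $\Pi_1(M)$, and $h$ is surjective.
\end{theorem}

\noindent\underline{Proof:}
Assume 2. The map $h$ induces a bijection on free homotopy classes, so $f$ has no periodic essential loop by Remark~\ref{examples}. If $c'$ is a lift of a loop $c$ under $f^k$, then $h\circ c'$ is a lift of $h\circ c$ under $\bar\alpha^k$.
So $|h\circ c'|$ is bounded independently of $k$ and $c'$. A lift $\tilde M\to N$ of $h$ is equivariant for two proper cocompact actions, so it is a quasi-isometry. Hence $|c'|$ is bounded as well, which proves 1.

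Now assume 1. Let $m_0$ be as in Definition~\ref{defs}, choose $\tilde m_0\in\tilde M$ above it, and let $\rho$ and $\theta$ be given by Theorem~\ref{linear}.

\medskip

\noindent{\em Step 1: $\rho$ is injective.}
Let $c$ be a loop at $m_0$ representing an element of $\ker\rho$. Since $\ker\rho$ is a normal subgroup of $\Gamma$ contained in $\varphi^k(\Gamma)$, all lifts of $c$ under $f^k$ are closed. For each $k$ we can choose such a lift $c_k$ so that the numbers
$|c_k|$ are bounded. The $c_k$ then lie in finitely many free homotopy classes, so $c_k$ is homotopic to $c_l$ for some $k<l$. Applying $f^l$, we see that $f^{l-k}\circ c$ is homotopic to $c$. Therefore $c$ is null-homotopic. From now on we identify $\Gamma$ with $\rho(\Gamma)$.

\medskip

\noindent{\em Step 2: $\Gamma$ is virtually nilpotent and torsion free.}
Let $Y_k=f^{-k}(m_0)$. For $y\in Y_k$, choose a point $\tilde y$ above $y$ at distance at most $\diam M$ from $\tilde m_0$. Let $\gamma_y\in\Gamma$ be the unique element with $\gamma_y\tilde f^k(\tilde y)=\tilde m_0$.

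Let $s$ belong to a fixed finite generating set of $\Gamma$. Take a path $\tilde c$ from $\tilde m_0$ to $s^{-1}\tilde m_0$, and let $c$ be its projection to $M$. The path $(\gamma_y\tilde f^k)^{-1}\circ\tilde c$ projects to the lift $c_y$ of $c$ under $f^k$ which starts at $y$.
It runs from $\tilde y$ to a point $b\tilde y'$, where $b\in\Gamma$ and $y'\in Y_k$ is the endpoint of $c_y$. The map $y\mapsto y'$ is a permutation of $Y_k$. From $s\gamma_y\tilde f^k(b\tilde y')=\tilde m_0$ we get $\gamma_{y'}=s\gamma_y\varphi^k(b)$, that is,
\[ \gamma_{y'}\theta^k=s\,(\gamma_y\theta^k)\,b. \]
The distance from $\tilde m_0$ to $b\tilde m_0$ is at most $|c_y|+2\,\diam M$. As $f$ is non-contracting on average, the average word length of $b$ is bounded independently of $k$.

So Lemma~\ref{inner} applies with $H(y)=\pi(\gamma_y\theta^k)$. It yields an element $\theta_0=\gamma\theta^k$, with $\gamma\in\Gamma$ and $k\geq1$, such that $\pi(\theta_0)=1$. Clearly $\theta_0\Gamma\theta_0^{-1}\subseteq\Gamma$. If $\beta\in\Gamma$ commutes with
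$\theta_0^j\in\Gamma\theta^{kj}$ for some $j\geq1$, then $\varphi^{kj}(\beta)$ is conjugate to $\beta$, and so $\beta=1$. By Lemma~\ref{unipotent}, applied to $\theta_0$, the group $\Gamma$ is virtually nilpotent.

Such a group has finitely many conjugacy classes of non-trivial elements of finite order (\cite[Chapter 8]{segal}), and $\varphi$ maps this finite set to itself. Since no such class is periodic, $\Gamma$ is torsion free.

\medskip

\noindent{\em Step 3: the affine model is expanding.}
By (I1), $\Gamma$ is the fundamental group of an infra-nilmanifold. Choose any such realization $\Gamma\subseteq N\rtimes F$. By (I2), $\varphi$ is conjugation by some $\alpha\in\Aff(N)$. Its linear part $\delta$ normalizes $F$. Give the vector space $E=N/[N,N]$ an $F$-invariant
Euclidean norm, and write $\bar\beta$ for the image in $E$ of $\beta\in N$. The group $\Gamma$ acts on $E$ by isometries, and $\beta\in\Gamma\cap N$ acts as the translation by $\bar\beta$. So there is a constant $L$ such that $\|\bar\beta\|\leq L(|c|+1)$ for every closed curve $c$ representing
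the conjugacy class of an element $\beta\in\Gamma\cap N$.

Fix $\beta\in\Gamma\cap N$ and a loop $c$ at $m_0$ representing it. The $d^k$ lifts of $c$ under $f^k$ join up to closed curves $c_1,\ldots,c_q$. If $c_i$ consists of $n_i$ lifts, then it represents an element $\beta_i$ for which $\varphi^k(\beta_i)$ is conjugate to $\beta^{n_i}$ in $\Gamma$. Hence
$\beta_i\in N$, and $\delta^k(\bar\beta_i)=n_i\mu_i(\bar\beta)$ for some $\mu_i\in F$. Since $\delta$ normalizes $F$, we get $\|\bar\beta_i\|=n_i\|\delta^{-k}(\bar\beta)\|$. Summing over $i$ gives
\[ d^k\,\|\delta^{-k}(\bar\beta)\|\leq L\Big(\sum_{f^k\circ c'=c}|c'|+d^k\Big). \]
So the sequence $\delta^{-k}(\bar\beta)$ is bounded. The vectors $\bar\beta$ form a lattice in $E$ which $\delta$ maps into itself. It follows that the eigenvalues of $\delta$ on $E$ are algebraic integers of modulus at least $1$.

Suppose that one of them, say $\lambda$, has modulus $1$. Then $\lambda^{-1}=\bar\lambda$ is an algebraic integer, so $\lambda$ is a unit. Its Galois conjugates all have modulus at least $1$ and their product is $\pm1$, so they all have modulus $1$. By Kronecker's theorem, $\lambda$ is a root of unity.
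By (I3) some power of $\varphi$ then fixes a non-trivial element, which is excluded. Hence all eigenvalues on $E$ have modulus $>1$. Every eigenvalue of $\alpha$ is a product of these, so $\bar\alpha$ is expanding.

\medskip

\noindent{\em Step 4: the semiconjugacy.}
This step is the classical argument of Shub and Franks. Give $N$ a left invariant metric which is also $F$-invariant. The Lipschitz constant of $\alpha^{-k}$ then tends to $0$. The space of continuous $\Gamma$-equivariant maps $\tilde M\to N$ is non-empty, because $N$ is contractible, and it is complete for the
uniform distance. The map $u\mapsto\alpha^{-1}\circ u\circ\tilde f$ preserves this space, and one of its iterates is a contraction. Its fixed point $\tilde h$ descends to the required map $h$.

Finally, for any $h$ as in 2, the image of a lift $\tilde h$ is $R$-dense in $N$ for some $R$, and it is invariant under $\alpha^{-1}$ for a suitable lift $\alpha$ of $\bar\alpha$. So it is dense, and $h$ is surjective by the compactness of $M$. \qed

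The theorem of \cite{dek} is the special case in which nothing is collapsed.

\begin{corollary}
If $f$ is expanding, then for every infra-nilmanifold with fundamental group $\Pi_1(M)$, of which there is at least one, $f$ is topologically conjugate to an expanding affine endomorphism of that infra-nilmanifold.
\end{corollary}

\noindent\underline{Proof:}
Theorem~\ref{main} applies by Remark~\ref{examples}. If $\tilde h(x)=\tilde h(y)$, then $\tilde h(\tilde f^k(x))=\tilde h(\tilde f^k(y))$ for all $k$. As $\tilde h$ is a quasi-isometry, $\tilde f^k(x)$ and $\tilde f^k(y)$ stay at bounded distance. The Lipschitz constant of $\tilde f^{-k}$ tends to $0$, so $x=y$.
Thus $h$ is a continuous bijection. \qed

In general $h$ is not injective, as one sees from the product of the doubling map of $S^1$ with the identity of $S^2$.

\medskip

We now drop all metric conditions. Note that $\Gamma_\varphi$ is trivial when $f$ is expanding and $\tilde f$ has a fixed point.

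\begin{theorem}\label{nofree}
Let $f$ be a self-covering of a closed connected manifold $M$ such that $\Gamma_\varphi$ is finite for some choice of $\tilde f$. Then $\Pi_1(M)$ is linear over $\Q$ modulo a finite normal subgroup, and it either contains a non-abelian free group or is virtually nilpotent.

If in the second case $\Pi_1(M)$ is torsion free, then every infra-nilmanifold with this fundamental group has an affine endomorphism $\bar\alpha$ and receives a map $h$ from $M$, inducing an isomorphism of fundamental groups, such that $h\circ f$ is homotopic to $\bar\alpha\circ h$.
\end{theorem}

\noindent\underline{Proof:}
Take $\rho$ and $\theta$ as in Theorem~\ref{linear}, so that $\ker\rho$ is finite. Suppose that $\Gamma$ contains no non-abelian free group. Then neither does $\rho(\Gamma)$, which is therefore virtually solvable by the Tits alternative (\cite{tits}). So $\lies=0$ and $\pi(\theta)=1$.

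If $\rho(\gamma)$ commutes with $\theta^k$, then $\gamma\in\varphi^{jk}(\gamma)\ker\rho\subseteq\varphi^{jk}(\Gamma)$ for all $j$, so $\gamma\in\Gamma_\varphi$. Hence Lemma~\ref{unipotent} shows that $\rho(\Gamma)$ is virtually nilpotent. The centralizer of $\ker\rho$ has finite index in $\Gamma$ and is a central extension of a
subgroup of $\rho(\Gamma)$. So $\Gamma$ is virtually nilpotent as well.

For the last assertion, take $\alpha$ from (I2) and let $h$ be a map inducing the identity of $\Gamma$. Then $h\circ f$ and $\bar\alpha\circ h$ are maps to an aspherical space which induce the same morphism up to conjugation, so they are homotopic. \qed

\begin{remark}
If $M$ is aspherical, the maps $h$ in Theorems~\ref{main} and~\ref{nofree} are homotopy equivalences. In dimensions at least $5$, $M$ is then homeomorphic to an infra-nilmanifold by \cite{fh}.
\end{remark}

\section{A strongly scale-invariant group which is not virtually nilpotent}

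We now show that Theorem~\ref{nofree} fails for abstract groups. Our starting point is the affine action of the lamplighter group on $\F_2[[x]]$, which Nekrashevych and Pete used to produce scale-invariant groups (\cite[Section 3.1]{np}, where the action is attributed to R.~Grigorchuk, Nekrashevych and
V.~Sushchanskii). They showed that all periodic rays have infinite stabilizers in that example. We add one non-linear substitution, which removes this obstruction.

Let $\sigma$ be the continuous automorphism of the field $\F_2((x))$ determined by
\[ \sigma(x)=x+x^2. \]
It preserves the $x$-adic valuation. Let $\Gamma$ be the group of permutations of $\F_2((x))$ generated by
\[ a:z\mapsto z+1,\qquad b:z\mapsto(1+x)z\qquad\mbox{and}\qquad\sigma. \]
We also consider the permutation
\[ \Theta:z\mapsto1+x\,\sigma(z). \]

\begin{theorem}\label{counter}
The group $\Gamma$ is solvable, of derived length at most $3$, and has exponential growth. The map $\varphi(\gamma)=\Theta\gamma\Theta^{-1}$ is an injective endomorphism of $\Gamma$ with
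\[ [\Gamma:\varphi(\Gamma)]=2\qquad\mbox{and}\qquad\bigcap_{k\geq0}\varphi^k(\Gamma)=1. \]
\end{theorem}

\noindent\underline{Proof:}
For $n\in\Z$ put $x_n=\sigma^n(x)$, so that $x_{n+1}=x_n(1+x_n)$. Let $U$ be the multiplicative group generated by all $1+x_n$, and let $R\subseteq\F_2[[x]]$ be its additive span. Then $R$ is a ring containing all $x_n$, and $U$ and $R$ are invariant under $\sigma^{\pm1}$.

The recursion shows that $x_n/x\in U$, and so $x_n\in xR$, for all $n$. Hence $1+x_n$ and its inverse are congruent to $1$ modulo $xR$. As $1\notin xR$, we find that
\begin{equation}\label{residue}
U\subseteq1+xR\qquad\mbox{and}\qquad R/xR\cong\F_2.
\end{equation}

The conjugates of $b$ by powers of $\sigma$ generate the group of multiplications by elements of $U$. The conjugates of $a$ by these multiplications generate the group of translations by elements of $R$. Therefore $\Gamma=R\rtimes(U\rtimes\langle\sigma\rangle)$ consists of the maps
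\[ [r,u,j]:\;z\mapsto u\,\sigma^j(z)+r\qquad(r\in R,\ u\in U,\ j\in\Z). \]
The triple is determined by the map, because $\sigma$ has infinite order: for $j\geq0$, $x_j$ is a polynomial of degree $2^j$. So $\Gamma$ is solvable of derived length at most $3$. Its subgroup $\langle a,b\rangle$ is the lamplighter group $\Z/2\Z\wr\Z$, since the powers of $1+x$ are linearly independent. Hence $\Gamma$ has exponential growth.

\medskip

Using $\Theta^{-1}(z)=\sigma^{-1}\big((z-1)/x\big)$, we compute that
\[ \Theta\,[r,u,j]\,\Theta^{-1}=[\,1-u'+x\sigma(r),\ u',\ j\,],\qquad\mbox{where}\quad u'=\sigma(u)\,\frac{x}{x_j}\in U. \]
So $\varphi$ is an injective endomorphism of $\Gamma$. For fixed $j$, the map $u\mapsto u'$ is a bijection of $U$. For fixed $u$ and $j$, the element $1-u'+x\sigma(r)$ runs through $xR$, by (\ref{residue}). Thus $\varphi(\Gamma)$ consists of all $[r,u,j]$ with $r\in xR$, and it has index $2$.

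\medskip

It remains to determine the intersection. Put $p_0=1$ and $p_j=x_0x_1\cdots x_{j-1}$ for $j\geq1$. Then $p_j$ has valuation $j$ and $x\sigma(p_j)=p_{j+1}$. So the series
\[ z_0=\sum_{j\geq0}p_j \]
is a fixed point of $\Theta$, and
\begin{equation}\label{iterate}
z_0=p_0+\cdots+p_{j-1}+p_j\,\sigma^j(z_0)\qquad\mbox{for all }j\geq0.
\end{equation}
The group $\Gamma$ preserves $\F_2[[x]]$, so $\varphi^k(\Gamma)$ preserves the set $\Theta^k(\F_2[[x]])=z_0+x^k\F_2[[x]]$. Hence every element of $\bigcap_k\varphi^k(\Gamma)$ fixes $z_0$.

The ring $R$ is contained in the field
\[ {\cal K}=\bigcup_{n\geq0}\F_2(x_{-n}), \]
which is an increasing union. We claim that $z_0\notin{\cal K}$. If $z_0\in\F_2(x_{-n})$ with $n\geq1$, then both $\sigma(z_0)$ and $x$ lie in $\F_2(x_{-n+1})$, and so does $z_0=1+x\sigma(z_0)$. Repeating this, we see that $z_0\in{\cal K}$ would imply $z_0=w(x)$ for a non-zero rational function $w$ satisfying
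\[ w(x)=1+x\,w(x+x^2). \]
Let $m$ be the degree of the numerator of $w$ minus that of its denominator. For the last term the corresponding number is $2m+1\neq0$, and so $m=\max(0,2m+1)$. No integer satisfies this equation, which proves the claim.

Finally, suppose that $[r,u,j]$ fixes $z_0$. After replacing this element by its inverse if necessary, we have $j\geq0$. Substituting (\ref{iterate}) into $z_0=u\sigma^j(z_0)+r$ gives
\[ \Big(1-\frac{u}{p_j}\Big)z_0\in{\cal K}. \]
By the claim, $u=p_j$. Comparing valuations, we get $j=0$. Then $u=1$, and therefore $r=0$. \qed

On the generators, the endomorphism is given by
\[ \varphi(a)=abab^{-1},\qquad\varphi(b)=a\sigma b\sigma^{-1}a,\qquad\varphi(\sigma)=ab^{-1}\sigma a. \]
By Theorem~\ref{nofree}, it is not induced by a self-covering of any closed manifold. The example thus shows that the compactness of $M$ is used in Section~3 for more than the finite generation of its fundamental group.

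\medskip

Our results leave the following case undecided.

\begin{question}
Let $f$ be a self-covering of a closed manifold $M$ for which $\Gamma_\varphi$ is finite. Is $\Pi_1(M)$ always virtually nilpotent?
\end{question}

By Theorem~\ref{nofree}, a counterexample would be linear over $\Q$, modulo a finite normal subgroup, and would contain a non-abelian free group. We also do not know whether a group as in Theorem~\ref{counter} can be finitely presented or torsion free.

\medskip

In conclusion, the affine model of a self-covering does not depend on expansion: it suffices that the covering does not contract on average and has no periodic essential loop. On the other hand, the group theoretic condition $\bigcap_k\varphi^k(\Gamma)=1$, taken by itself, is not enough to force polynomial growth.

\end{document}
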